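\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\haus}{\mathcal H}
\newcommand{\eps}{\epsilon}
\newcommand{\modu}{\operatorname{mod}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inte}{\operatorname{int}}

\newtheorem{theorem}{\textbf{THEOREM}}[section]
\newtheorem{lemma}[theorem]{\textsc{Lemma}}
\newtheorem{proposition}[theorem]{\textsc{Proposition}}
\newtheorem{corollary}[theorem]{\textsc{Corollary}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\textsc{Definition}}
\newtheorem{question}[theorem]{\textsc{Question}}
\newtheorem{example}[theorem]{\textsc{Example}}

\begin{document}

\title{Uniformization of metric surfaces with an arbitrary measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the metric planes and spheres, equipped with an arbitrary locally finite Borel measure, that are quasiconformally equivalent to the standard plane, disk, or sphere. Two conditions are needed: a length-area inequality of Besicovitch type, and an upper bound for the smaller of the two moduli of a quadrilateral. The first condition alone characterizes the existence of a weakly quasiconformal parametrization, and we find the sharp dilatation. No assumption is made on the Hausdorff $2$-measure. When the measure is the Hausdorff $2$-measure, the first condition is automatic, and our result weakens the reciprocality conditions of Rajala and Ntalampekos--Romney.
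\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

The non-smooth uniformization problem asks which metric surfaces can be parametrized by standard ones with controlled distortion. Bonk and Kleiner \cite{BK} solved the quasisymmetric version for Ahlfors $2$-regular spheres. Rajala \cite{Ra} considered quasiconformal (QC) maps on metric planes with locally finite Hausdorff measure $\haus^2$. He proved that such a space is QC equivalent to a planar domain exactly when it is \emph{reciprocal}. This means that the product $M_1M_2$ of the two moduli of a quadrilateral is bounded uniformly from above and below, and that points have zero capacity.

This theorem has since been improved in several ways. Romney \cite{Ro} found the sharp dilatation, and Ikonen \cite{Ik} treated surfaces of general topology. Rajala and Romney \cite{RR} showed that the lower bound for $M_1M_2$ always holds; the sharp bound is due to Eriksson-Bique and Poggi-Corradini \cite{EP}. Meier and Wenger \cite{MW} and Ntalampekos and Romney \cite{NR1} constructed \emph{weakly} QC parametrizations of length surfaces without assuming reciprocality; see also \cite{MVW}. The strongest results known to us are those of Ntalampekos and Romney \cite[Theorems 1.2, 1.3 and 1.8]{NR2}. They proved that every metric surface with locally finite $\haus^2$ has a weakly QC parametrization, and that it has a QC parametrization if $M_1M_2$ is bounded from above. See \cite{Nt} for a survey.

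All of these results concern the measure $\haus^2$ and require it to be locally finite. Modulus and quasiconformality, however, make sense for any measure, and a surface of infinite Hausdorff dimension can be conformally equivalent to the plane (Example \ref{ex:dim}). Rajala, Rasimus and Romney \cite{RRR} gave a sufficient condition for a related problem, in which a general measure is also used to redefine the lengths of paths. Their proof is a reduction to the case of $\haus^2$.

In this paper we give necessary and sufficient conditions for both QC and weakly QC uniformization with respect to an arbitrary measure. We also replace the upper bound for the product $M_1M_2$ by an upper bound for $\min\{M_1,M_2\}$. This improves the criterion of \cite{NR2} already in the original setting of \cite{Ra}.

\subsection{Definitions}

Throughout, $X=(X,d)$ is a metric space homeomorphic to $\R^2$ or $\Sp$, and $\mu$ is a Borel measure on $X$ that is finite on compact sets. Paths are defined on compact intervals, and $|\gamma|$ is the image of $\gamma$. The \emph{modulus} of a path family $\Gamma$ in $X$ is
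$$
\modu(\Gamma)=\inf_\rho\int_X\rho^2\,d\mu,
$$
where $\rho$ ranges over the \emph{admissible} functions: Borel functions $\rho\ge0$ with $\int_\gamma\rho\,ds\ge1$ for all rectifiable $\gamma\in\Gamma$. We write $\modu(E,F;G)$ for the modulus of the paths joining $E$ and $F$ in $G$. The \emph{model surfaces} $\R^2$, $\mathbb D$ and $\Sp$ carry their usual metrics and area measures $|\cdot|$.

\begin{definition}
A map is \emph{monotone} if it is a continuous, proper surjection with connected fibers. Let $\Omega$ be a model surface and $K>0$. A monotone map $h:\Omega\to X$ is a \emph{weakly $K$-QC parametrization} if
\begin{equation}\label{weak}
\modu(\Gamma)\le K\modu(h\Gamma)
\end{equation}
for all path families $\Gamma$ in $\Omega$. A homeomorphism $h$ is \emph{$K$-QC} if both $h$ and $h^{-1}$ satisfy \eqref{weak}.
\end{definition}

A \emph{Jordan region} is a set homeomorphic to a closed disk. A \emph{quadrilateral} is a Jordan region $Q$ whose boundary is divided into four consecutive closed arcs $\zeta_1,\dots,\zeta_4$. For $i=1,2$ we define its \emph{moduli} and \emph{widths} by
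\begin{align*}
M_i(Q)&=\modu(\zeta_i,\zeta_{i+2};Q),\\
w_i(Q)&=\inf\{\diam F:\ F\subset Q\text{ is a continuum meeting }\zeta_i\text{ and }\zeta_{i+2}\}.
\end{align*}
In a model surface, $M_1(Q)M_2(Q)=1$.

\begin{definition}
Let $\beta,\kappa>0$. We say that $(X,\mu)$ satisfies \eqref{B}, respectively \eqref{U}, if for every quadrilateral $Q\subset X$
\begin{gather}
w_1(Q)\,w_2(Q)\le\beta\,\mu(Q),\tag{B}\label{B}\\
\min\{M_1(Q),M_2(Q)\}\le\kappa.\tag{U}\label{U}
\end{gather}
\end{definition}

Testing with constant functions gives $M_i(Q)\le\mu(Q)/w_i(Q)^2$. Thus the lower reciprocality bound $M_1M_2\ge\beta^{-2}$ implies \eqref{B}. The upper bound $M_1M_2\le\kappa^2$ implies \eqref{U}.

\subsection{Main Results}

\begin{theorem}\label{main}
There is a QC homeomorphism from a model surface onto $(X,\mu)$ if and only if \eqref{B} and \eqref{U} hold for some $\beta$ and $\kappa$. The dilatation can be bounded in terms of $\beta$ and $\kappa$ only.
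\end{theorem}

In particular, Rajala's theorem holds for every measure, and without the condition on points. The measure $\haus^2$ always satisfies \eqref{B}, see Example \ref{ex:haus}. So we have the following.

\begin{corollary}\label{cor}
Suppose that $\mu=\haus^2$ is locally finite. Then $X$ is QC equivalent to a model surface if and only if there is no sequence of quadrilaterals in $X$ whose two moduli both tend to infinity.
\end{corollary}

Condition \eqref{B} alone characterizes weakly QC uniformization.

\begin{theorem}\label{mainweak}
If $(X,\mu)$ satisfies \eqref{B}, then it has a weakly $K$-QC parametrization with
$$
K=\frac{2}{\sqrt3}\,\beta .
$$
The constant $2/\sqrt3$ is sharp. Conversely, if $(X,\mu)$ has a weakly $K$-QC parametrization, then $M_1(Q)M_2(Q)\ge K^{-2}$ for all $Q$, and so \eqref{B} holds with $\beta=K$.
\end{theorem}

Both theorems rest on a result in which no measure is given. Call a quadrilateral \emph{$\eps$-thick} if both of its widths exceed $\eps$. Let $N(Y,\eps)$ be the supremum of the cardinalities of families of pairwise disjoint $\eps$-thick quadrilaterals in $Y$.

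\begin{theorem}\label{mainsob}
For a metric space $Y$ homeomorphic to $\Sp$, the following are equivalent.
\begin{itemize}
\item[(i)] There is a monotone map $h:\Sp\to Y$ of Sobolev class $N^{1,2}$.
\item[(ii)] Some finite Borel measure on $Y$ satisfies \eqref{B}.
\item[(iii)] $\liminf_{\eps\to0}\eps^2N(Y,\eps)<\infty$.
\end{itemize}
\end{theorem}

\subsection{Organization of the paper}

Section \ref{sec:ex} contains examples, including the one that proves sharpness in Theorem \ref{mainweak}.

The main new step is in Section \ref{sec:cut}. There we cut an arbitrary metric sphere into $O(1+N(Y,\eps))$ cells whose boundaries have diameter $O(\eps)$. Bounds for combinatorial area by means of a rectangle inequality go back to Bowditch \cite{Bow}, and related decompositions of geodesic disks appear in \cite{LWY}. Our argument works with diameters instead of lengths, so it needs no rectifiable paths and no coarea inequality.

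In Section \ref{sec:sob} we replace the cells by polyhedral ones, apply the classical uniformization theorem, and pass to the limit. This scheme is due to Ntalampekos and Romney \cite{NR1,NR2}, whose polyhedra come from geodesic triangulations. In Section \ref{sec:min} we improve the resulting map by minimizing energy, following Lytchak and Wenger \cite{LW1,LW2}, and compare its energy with $\mu$. Theorem \ref{mainweak} is proved in Section \ref{sec:weak}.

Condition \eqref{U} enters in Sections \ref{sec:inv} and \ref{sec:qc}, where we show that the map is invertible and QC. Section \ref{sec:rem} contains remarks on the dilatation bounds. Our proofs of the results above do not use any of the earlier uniformization theorems for metric surfaces.

\section{Examples}\label{sec:ex}

We will verify \eqref{B} with the following functions. Let $Q$ be a quadrilateral, $0<L_i<w_i(Q)$ for $i=1,2$, and $\delta>0$. For $x\in Q$, let $v_i(x)$ be the infimum of $\sum_j d(x_{j-1},x_j)$ over finite chains in $Q$ from $\zeta_i$ to $x$ with steps shorter than $\delta$. Then $v_i=0$ on $\zeta_i$, and $v_i$ is $1$-Lipschitz on sets of diameter less than $\delta$. If $\delta$ is small, then $v_i\ge L_i$ on $\zeta_{i+2}$. Otherwise a Hausdorff limit of chains would be a continuum of diameter at most $L_i$ meeting $\zeta_i$ and $\zeta_{i+2}$.

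\begin{example}\label{ex:haus}
If $\haus^2$ is locally finite, then it satisfies \eqref{B} with $\beta=4/\pi$. This follows from \cite{EP}, and also from the following standard argument. For $0<t<L_1$ the set $v_1^{-1}(t)$ separates $\zeta_1$ from $\zeta_3$ in $Q$, so it contains a continuum meeting $\zeta_2$ and $\zeta_4$. Eilenberg's coarea inequality \cite[2.10.25]{Fe}, applied on small Borel pieces of $Q$, gives
$$
L_1w_2(Q)\le\int_0^{L_1}\haus^1(v_1^{-1}(t))\,dt\le\frac4\pi\haus^2(Q).
$$
\end{example}

\begin{example}\label{ex:hex}
Let $X$ be $\R^2$ with the norm $\|\cdot\|$ whose unit ball is a regular hexagon circumscribed about $\mathbb D$. Let $\mu$ be Lebesgue measure. The gradient of a $1$-Lipschitz function on $X$ lies in a regular hexagon inscribed in the unit circle, and two such vectors have determinant at most $\sqrt3/2$. By the Poincar\'e--Miranda theorem, $(v_1,v_2)(Q)\supset[0,L_1]\times[0,L_2]$. So the area formula gives \eqref{B} with $\beta=\sqrt3/2$.

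We claim that every weakly $K$-QC parametrization $h$ of $X$ has $K\ge1$. This proves the sharpness in Theorem \ref{mainweak}. The non-constant paths through a point of $X$ have modulus zero, while the paths joining two disjoint non-trivial continua in a planar domain have positive modulus. Thus $h$ is a homeomorphism. By \eqref{weak} it is QC in the classical sense, so it has an invertible differential $A$ at some point \cite[Sections 32--34]{Va}. Fix a Euclidean unit vector $v$. Consider small squares around that point with a side parallel to $v$, and apply \eqref{weak} to the segments crossing them in direction $v$. In the limit, $\|Av\|^2\le K|\det A|$. Hence the unit ball of $X$ contains an ellipse of area $\pi/K$. The ellipse of maximal area in this hexagon is $\mathbb D$, so $K\ge1$.
\end{example}

\begin{example}\label{ex:dim}
Our theorems apply to spaces of infinite Hausdorff dimension. For binary words $w$ of length $|w|=k\ge1$, choose inductively closed disks $D_w\subset\R^2$ of radius at most $2^{-k}$, pairwise disjoint for each $k$, and smaller concentric disks $D'_w$ with $D_{w0}\cup D_{w1}\subset\inte D_w'$. Take $D'_w$ so small that there is a continuous radial function $\rho_w\ge0$, compactly supported in $\inte D_w\setminus D'_w$, with integral $1$ over each radius and $\int\rho_w^2\,dx\le8^{-k}$. Let $\mathcal C$ be the resulting Cantor set, and put
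$$
\omega=1+\sum_w|w|^{-2}\rho_w,\qquad d(x,y)=\inf_{\gamma}\int_\gamma\omega\,ds,\qquad d\mu=\omega^2dx,
$$
where $\gamma$ joins $x$ and $y$. The $d$-diameter of $D_w$ is at most $C\sum_{j\ge k}j^{-2}$, so $d$ induces the usual topology. Points of $\mathcal C$ in different disks of generation $k$ are at least $k^{-2}$ apart. By the mass distribution principle, $(\mathcal C,d)$ has infinite dimension.

The identity map from $\R^2$ to $(\R^2,d,\mu)$ preserves the modulus of families of paths avoiding $\mathcal C$, since $\omega$ is continuous off $\mathcal C$. The non-constant paths meeting $\mathcal C$ have modulus zero in both spaces, because the square integrable functions $\sum_w\rho_w$ and $\omega^{-1}\sum_w\rho_w$, respectively, have infinite integral over them. So the identity is $1$-QC.
\end{example}

Neither condition in Theorem \ref{main} can be omitted. The Euclidean plane with $d\mu=\min\{|x|,1\}\,dx$ satisfies \eqref{U} but not \eqref{B}. The space in \cite[Example 2.1]{Ra} satisfies \eqref{B} but not \eqref{U}.

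\section{Decomposition into small cells}\label{sec:cut}

In Sections \ref{sec:cut}--\ref{sec:min}, $Y$ is any metric space homeomorphic to $\Sp$. By uniform continuity there is a non-decreasing function $\tau$, with $\tau(t)\to0$ as $t\to0$, such that every Jordan curve in $Y$ of diameter at most $t$ bounds a Jordan region of diameter at most $\tau(t)$. Our goal in this section is the following.

\begin{proposition}\label{cells}
There are $n_0\in\mathbb N$ and $\eps_0>0$ with the following property. If $0<\eps<\eps_0$ and $N(Y,\eps)<\infty$, then there is a finite graph embedded in $Y$, with at most $48(n_0+N(Y,\eps))$ edges, all of whose closed faces $P$ are Jordan regions with at least three edges and
$$
\diam\partial P\le56\eps,\qquad\diam P\le\tau(56\eps).
$$
\end{proposition}

Fix $\eps>0$. An \emph{$n$-gon} is a Jordan region $P\subset Y$ whose boundary is divided into consecutive closed arcs $e_1,\dots,e_n$, called \emph{sides}. The sides may have any size. A \emph{cut} is an arc in $P$ of diameter at most $8\eps$ that joins interior points of two different sides and otherwise lies in $\inte P$. A cut joining $e_i$ and $e_j$ divides $P$ into an $(m+2)$-gon and an $(n-m+2)$-gon, where $m=|i-j|$ and the cut counts as one side of each. We call $e_i$ and $e_j$ \emph{far} if $3\le m\le n-3$.

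\begin{lemma}\label{onecut}
Let $P$ be an $n$-gon, $n\ge8$. Then there is a cut that either
\begin{itemize}
\item[(a)] joins two far sides, or
\item[(b)] cuts off a polygon with at most five sides whose interior contains an $\eps$-thick quadrilateral.
\end{itemize}
\end{lemma}

\begin{proof}
We identify $P$ topologically with the closed unit disk; diameters still refer to $d$. If a continuum in $P$ of diameter less than $8\eps$ meets two far sides, then a small connected neighborhood of it contains a cut as in (a). So we assume that there is no such continuum. Put
$$
A=e_1\cup e_2,\qquad B=e_3\cup e_4,\qquad J=e_5\cup\dots\cup e_n .
$$
Then
\begin{equation}\label{tripod}
\text{no continuum in $P$ of diameter less than $8\eps$ meets $A$, $B$ and $J$.}
\end{equation}
Indeed, suppose that such a continuum meets $e_k$, $k\ge5$. Meeting $A$ forces $k\ge n-1\ge7$, while meeting $B$ forces $k\le6$.

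Let $\mathcal F$ be the family of continua in $P$, single points included, that meet both $A$ and $B$ and have diameter at most $2\eps$. This family is compact in the Hausdorff metric, so its union $Z$ is compact. The set $Z$ contains the common point $p$ of $A$ and $B$, and it misses $J$ by \eqref{tripod}. Follow any path in $P$ from $p$ to $J$, starting from the last time it is in $Z$. We get a continuum $C\in\mathcal F$ and a path $\eta$ from $C$ to $J$ that avoids $Z$ after its initial point.

For $x\in P$, let $u(x)$ be the infimum of the diameters of the continua in $P$ that contain $x$ and meet $C$. Then
\begin{equation}\label{osc}
|u(x)-u(y)|\le\diam F\quad\text{if $F\subset P$ is a continuum containing $x$ and $y$.}
\end{equation}
In particular, $u$ is continuous. Moreover $u\ge\dist(\cdot,C)$, $u=0$ on $C$, and $u>3\eps$ on $J$ by \eqref{tripod}. Choose a smooth function $v$ on the closed disk with $|u-v|<\eps/10$. Choose
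$$
s_1\in(\eps/5,\eps/2),\qquad s_2\in(2\eps,5\eps/2)
$$
that are regular values of both $v$ and $v|\partial P$ and are not attained at the vertices of $P$.

For $k=1,2$, the set $v^{-1}(s_k)$ is a finite disjoint union of Jordan curves in $\inte P$ and arcs meeting $\partial P$ exactly at their endpoints. It separates $C$ from $J$, hence so does one of its components $\sigma_k$. The connected sets $A$ and $B$ each meet both $C$ and $J$, so each of them meets $\sigma_k$. Since $p\notin\sigma_k$, it follows that $\sigma_k$ is an arc from $A$ to $B$. Since $u<3\eps$ on $\sigma_k$, its diameter is at most $\diam C+6\eps\le8\eps$. Thus $\sigma_k$ is a cut.

The disjoint arcs $\sigma_1$ and $\sigma_2$ divide $P$ into three parts. The first contains $p$ and $C$, and the last contains $J$. The middle one is a quadrilateral $R$, disjoint from $C$, whose edges are $\sigma_1$, $\sigma_2$, and subarcs of $A$ and $B$. We claim that $R$ is $\eps$-thick. By \eqref{osc}, a continuum in $R$ meeting $\sigma_1$ and $\sigma_2$ has diameter at least $s_2-s_1-\eps/5>\eps$. Next, some subpath of $\eta$ joins $\sigma_1$ and $\sigma_2$ in $R$ and avoids $Z$. A continuum in $R$ meeting the other two edges intersects this subpath. So it does not belong to $\mathcal F$, and its diameter exceeds $2\eps$. The claim follows.

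Write $R=\psi([0,1]^2)$, where the homeomorphism $\psi$ respects the edges. By uniform continuity, $\psi([t,1-t]^2)\subset\inte R$ is still $\eps$-thick for small $t>0$. Finally, each $\sigma_k$ joins two of the sides $e_1,\dots,e_4$. So (b) holds for the cut between $R$ and the last part.
\end{proof}

\begin{lemma}\label{manycuts}
Let $P$ be an $n$-gon, $n\ge5$, and suppose $N=N(\inte P,\eps)<\infty$. Then at most $n-5+2N$ successive cuts divide $P$ into polygons with at most seven sides each.
\end{lemma}

\begin{proof}
We use induction on $n+2N$. If $n\le7$, no cuts are needed. Otherwise we apply Lemma \ref{onecut}.

In case (a), the parameters of the two pieces satisfy $5\le n_k\le n-1$, $n_1+n_2=n+4$ and $N_1+N_2\le N$. The induction hypothesis applies to both, and the number of cuts is at most
$$
1+(n_1-5+2N_1)+(n_2-5+2N_2)\le n-5+2N.
$$

In case (b), one piece needs no further cuts. The other has $n'$ sides, where $n-1\le n'\le n+1$, and its parameter $N'$ is at most $N-1$. Thus $n'+2N'\le n+2N-1$, and the number of cuts is at most $1+(n'-5+2N')\le n-5+2N$.
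\end{proof}

\begin{proof}[Proof of Proposition \ref{cells}]
We first find a Jordan curve of definite size made of few small arcs. Fix Jordan regions $D$ and $P_0$ with $D\subset\inte P_0$, and let
$$
c=\min\{\diam D,\ \diam(Y\setminus P_0),\ \dist(D,\partial P_0)\}>0 .
$$
Choose $t>0$ with $\tau(7t)<c$. Divide $\partial P_0$ into $n_0\ge5$ sides of diameter at most $t$, and put $\eps_0=t/8$. Let $\eps<\eps_0$ and $N=N(Y,\eps)$.

Apply Lemma \ref{manycuts} to $P_0$. Each cut increases the number of edges by at most three, so we get a graph with at most $n=4n_0+6N$ edges. Every side of a resulting polygon lies in a cut or in a side of $P_0$. Hence the boundary of the polygon has diameter at most $7t$. Its complement has diameter at least $c$, so the polygon itself has diameter at most $\tau(7t)<c$. Therefore the union $W$ of the polygons meeting $D$ is disjoint from $\partial P_0$. The subgraph $\partial W$ separates $D$ from $Y\setminus P_0$, so it contains a Jordan curve that does the same. The edges of this curve lie in cuts. After subdividing, the curve consists of exactly $n$ arcs of diameter at most $8\eps$.

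We keep only this curve, and apply Lemma \ref{manycuts} to the two $n$-gons it bounds. The resulting graph has at most
$$
n+3(2n+2N)=28n_0+48N
$$
edges. Each face is bounded by at most seven arcs of diameter at most $8\eps$. Each face also misses $D$ or $Y\setminus P_0$, so its complement has diameter at least $c>\tau(56\eps)$. Hence the face has diameter at most $\tau(56\eps)$.
\end{proof}

\section{Existence of Sobolev parametrizations}\label{sec:sob}

In this section we prove Theorem \ref{mainsob}. We first recall some facts from \cite[Chapters 5--7]{HKST}.

A Borel function $g\ge0$ is a \emph{weak upper gradient} of a continuous map $F:(Z,\nu)\to(Z',\nu')$ between metric measure spaces if the distance between the endpoints of $F\circ\gamma$ is at most $\int_\gamma g\,ds$ for all rectifiable $\gamma$ outside a family of modulus zero. If $g\in L^2_{\rm loc}$, then outside such a family $F\circ\gamma$ is rectifiable and $\int_{F\circ\gamma}\rho\,ds\le\int_\gamma(\rho\circ F)g\,ds$ for all Borel $\rho\ge0$. Testing with $(\rho\circ F)g$ shows that
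\begin{equation}\label{analytic}
\int_{F^{-1}(A)}g^2\,d\nu\le K\nu'(A)\ \text{ for all Borel }A
\quad\Longrightarrow\quad
\modu(\Gamma)\le K\modu(F\Gamma)\ \text{ for all }\Gamma.
\end{equation}

Let $h$ be a continuous map from an open set $W\subset\Sp$ into a metric space with a dense sequence $(x_i)$. We call $h$ \emph{Sobolev} if it has a weak upper gradient in $L^2_{\rm loc}$. Put
$$
u_i=d(x_i,h(\cdot)),\qquad g_h=\sup_i|\nabla u_i| .
$$
Then $h$ is Sobolev if and only if all $u_i\in W^{1,2}_{\rm loc}$ and $g_h\in L^2_{\rm loc}$. In this case $g_h$ is the minimal weak upper gradient of $h$. The \emph{energy} $\int_Wg_h^2$ is conformally invariant.

Suppose that each $u_i$ is the uniform limit of functions $u_{i,n}\in W^{1,2}_{\rm loc}(W)$ with $|\nabla u_{i,n}|\le g_n$, where $(g_n)$ is bounded in $L^2(W)$. Every weak subsequential limit of $(g_n)$ then dominates each $|\nabla u_i|$. So $h$ is Sobolev, and
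\begin{equation}\label{lsc}
\int_Wg_h^2\le\liminf_{n\to\infty}\int_Wg_n^2 .
\end{equation}

We also use Youngs' theorem \cite{Yo}: a map between topological $2$-spheres is monotone if and only if it is a uniform limit of homeomorphisms. The next lemma is a form of the Courant--Lebesgue argument.

\begin{lemma}\label{compact}
Let $h_n:\Sp\to Y$ be monotone maps such that
\begin{equation}\label{modbound}
\limsup_{n\to\infty}\ \modu\{\gamma:\ \diam h_n(|\gamma|)\ge\delta\}<\infty\quad\text{for every }\delta>0.
\end{equation}
Then, after precomposition with M\"obius transformations, a subsequence converges uniformly to a monotone map.
\end{lemma}

\begin{proof}
By Youngs' theorem we may replace $h_n$ by a homeomorphism within distance $1/n$; this preserves \eqref{modbound}. Normalize so that $h_n(z_k)=y_k$ for fixed triples of distinct points $z_k\in\Sp$ and $y_k\in Y$. Fix $R>0$ so that every closed disk of radius $R$ contains at most one $z_k$.

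Let $\delta>0$ be so small that $\tau(\delta)<\min_{k\ne l}d(y_k,y_l)$. The modulus of the family of circles $\partial B(z,t)$, $r<t<R$, is independent of $z$ and tends to infinity as $r\to0$. So by \eqref{modbound} there is $r>0$ such that, for all $z$ and all large $n$, the image of one of these circles has diameter less than $\delta$. The image of its exterior contains two of the points $y_k$. Hence $\diam h_n(B(z,r))\le\tau(\delta)$. Thus $(h_n)$ is equicontinuous, and the theorems of Arzel\`a--Ascoli and Youngs give the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainsob}]
Assume (iii). Let $\eps\to0$ along a sequence on which $\eps^2N(Y,\eps)$ is bounded, and take the graph of Proposition \ref{cells}. Triangulate each face as a cone over its boundary. This gives at most $96(n_0+N(Y,\eps))$ triangles. Identify each of them with a Euclidean equilateral triangle of side $1$, consistently along the edges. Then $Y$ becomes a polyhedral sphere, and hence a Riemann surface. The classical uniformization theorem gives a conformal homeomorphism $h_\eps:\Sp\to Y$. Let $|h_\eps'|$ be the norm of its differential with respect to the polyhedral metric, and put $g_\eps=112\eps|h'_\eps|$. Then
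\begin{equation}\label{energy}
\int_{\Sp}g_\eps^2\le96\cdot112^2\,\eps^2(n_0+N(Y,\eps)),
\end{equation}
which is bounded.

Let $\phi$ be $1$-Lipschitz on $(Y,d)$. Define a function $\phi_\eps$, affine on each triangle, as follows. At the vertices of the graph it equals $\phi$. At the apex of a face it takes the value of $\phi$ at one of the vertices of that face. On each triangle $\phi_\eps$ oscillates by at most $56\eps$, so its gradient has norm at most $112\eps$. Since finite sets are removable, $\phi_\eps\circ h_\eps\in W^{1,2}(\Sp)$, and
\begin{equation}\label{approx}
|\nabla(\phi_\eps\circ h_\eps)|\le g_\eps,\qquad|\phi_\eps-\phi|\le\tau(56\eps).
\end{equation}

Taking distance functions for $\phi$, we get
$$
\diam h_\eps(|\gamma|)\le\int_\gamma g_\eps\,ds+2\tau(56\eps)
$$
for all rectifiable $\gamma$ avoiding the preimages of the vertices of the triangulation. The other non-constant paths have modulus zero, so \eqref{energy} implies \eqref{modbound}. By Lemma \ref{compact} we may assume that $h_\eps$ converges uniformly to a monotone map $h$. Then $\phi_\eps\circ h_\eps\to\phi\circ h$ uniformly. By \eqref{energy}, \eqref{approx} and \eqref{lsc}, $h$ is Sobolev. This proves (i).

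Assume (i), and define $\mu(A)=\int_{h^{-1}(A)}g_h^2$. Then $h$ is weakly $1$-QC by \eqref{analytic}, and (ii) follows from Proposition \ref{necessity} below. Finally, (ii) gives $\eps^2N(Y,\eps)\le\beta\mu(Y)$ for every $\eps$, and hence (iii).
\end{proof}

\begin{proposition}\label{necessity}
If $(X,\mu)$ has a weakly $K$-QC parametrization $h:\Omega\to X$, then $M_1(Q)M_2(Q)\ge K^{-2}$ for every quadrilateral $Q\subset X$.
\end{proposition}

\begin{proof}
Write $E^\delta$ for the open $\delta$-neighborhood of $E$, and let
$$
M_i^\delta=\modu(\zeta_i^\delta,\zeta_{i+2}^\delta;Q^\delta).
$$
If $X$ is not compact, extend $h$ to a monotone map between the one-point compactifications. Approximate $h$ by a homeomorphism $\tilde h$, using Youngs' theorem, and let $\tilde Q=\tilde h^{-1}(Q)$. If the approximation is good enough, then $\tilde Q\subset\Omega$, and $h$ maps $\tilde Q$ into $Q^\delta$ and its edges into the corresponding sets $\zeta_k^\delta$. Thus
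$$
1=M_1(\tilde Q)M_2(\tilde Q)\le K^2M_1^\delta M_2^\delta .
$$

It remains to show that $\lim_{\delta\to0}M_i^\delta\le M_i(Q)$. Fix a compact neighborhood $V$ of $Q$ and $0<\eta<1$. By the Vitali--Carath\'eodory theorem there is a lower semicontinuous function $\rho\ge c>0$ on $V$, admissible for $M_i(Q)$, with $\int_V\rho^2\,d\mu\le M_i(Q)+\eta$. We claim that $\rho/(1-\eta)$ is admissible for $M_i^\delta$ when $\delta$ is small. Otherwise there are $\delta_j\to0$ and paths $\gamma_j$ in the corresponding families with $\int_{\gamma_j}\rho\,ds<1-\eta$. Their lengths are at most $1/c$. After reparametrization, a subsequence converges uniformly to a rectifiable path $\gamma$ joining $\zeta_i$ and $\zeta_{i+2}$ in $Q$. Lower semicontinuity gives $\int_\gamma\rho\,ds\le1-\eta$, a contradiction. Letting $\eta\to0$ finishes the proof.
\end{proof}

\section{Dilatation of energy minimizers}\label{sec:min}

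Suppose that $Y$ satisfies the conditions of Theorem \ref{mainsob}. For a Sobolev map of energy $E$, the modulus in \eqref{modbound} is at most $E/\delta^2$. So Lemma \ref{compact} and \eqref{lsc} give a map $h$ of least energy among the monotone Sobolev maps $\Sp\to Y$. We call $h$ a \emph{minimizer}. It is defined without reference to a measure on $Y$.

\begin{proposition}\label{minimizer}
Let $h:\Sp\to Y$ be a minimizer.
\begin{itemize}
\item[(i)] We have $g_h=0$ almost everywhere on the union of the non-trivial fibers of $h$.
\item[(ii)] Let $U\subset Y$ be open, and let $\mu$ be a finite Borel measure on $U$ such that \eqref{B} holds for all quadrilaterals in $U$. Then
$$
\int_{h^{-1}(A)}g_h^2\le\frac{2\beta}{\sqrt3}\,\mu(A)\quad\text{for all Borel sets }A\subset U.
$$
\end{itemize}
\end{proposition}

In the proof we use a stereographic coordinate $z\in\R^2$, take gradients in the Euclidean metric, and write $g=g_h$. Inequality \eqref{isotropy} below is the isotropy property of energy minimizers found in \cite{LW1}.

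\begin{lemma}\label{determinant}
For almost every $z$,
$$
\sup_{i,j}|\det(\nabla u_i(z),\nabla u_j(z))|\ge\frac{\sqrt3}{2}g(z)^2 .
$$
\end{lemma}

\begin{proof}
Let $A\in SL_2(\R)$, and let $E\subset\R^2$ be measurable. The measurable Riemann mapping theorem gives a QC homeomorphism $\psi$ of $\Sp$ whose complex dilatation equals that of $(A^{T})^{-1}$ on $E$ and vanishes elsewhere. The map $h\circ\psi^{-1}$ is monotone and Sobolev. By the chain rule and a change of variables, its energy is
$$
\int_E\sup_i|A\nabla u_i|^2+\int_{\R^2\setminus E}g^2 .
$$
We apply minimality for all $E$ and for a countable dense set of matrices. It follows that, for almost every $z$,
\begin{equation}\label{isotropy}
\sup_i|A\nabla u_i(z)|\ge g(z)\quad\text{for all }A\in SL_2(\R).
\end{equation}

Fix such a point with $0<g(z)<\infty$. Let $\Sigma$ be the closure of the set of vectors $\nabla u_i(z)/g(z)$. If the lemma fails at $z$, then the lines spanned by the unit vectors in $\Sigma$ make pairwise angles less than $\pi/3$. So they all lie within angle $\pi/6$ of one line, which we take as the first coordinate axis. Let $A=\operatorname{diag}(e^{-t},e^t)$ with $t>0$ small. If $\xi\in\Sigma$ and $\xi_1^2\ge2\xi_2^2$, then
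$$
|A\xi|^2\le\frac{2e^{-2t}+e^{2t}}3<1.
$$
The compact set $\{\xi\in\Sigma:\xi_1^2\le2\xi_2^2\}$ contains no unit vectors, so $|A\xi|<1$ there as well. Thus $\max_\Sigma|A\xi|<1$, contradicting \eqref{isotropy}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{minimizer}]
Let $G$ be the set of points $z$ such that $0<g(z)<\infty$, Lemma \ref{determinant} holds at $z$, $z$ is a Lebesgue point of $g^2$ and of every $\nabla u_i$, and every $u_i$ is differentiable at $z$ in the $L^1$ sense. Almost every point of $\{g>0\}$ belongs to $G$, see \cite[Section 6.1]{EG}.

Fix $1/2<\theta<1$ and $z\in G$. Choose $i,j$ so that the differential $L$ of $F=(u_i,u_j)$ at $z$ satisfies
$$
|\det L|\ge\theta\frac{\sqrt3}2g(z)^2 .
$$
Since $\|L\|\le\sqrt2g(z)$, the parallelogram $\Pi=L^{-1}([-1,1]^2)$ has eccentricity bounded by an absolute constant. The error $e(w)=F(z+w)-F(z)-Lw$ satisfies
$$
\int_{r\Pi}\big(r^{-1}|e|+|De|\big)\,dw=o(r^2)\quad\text{as }r\to0 .
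$$
By Fubini's theorem there is $t\in(r/2,r)$ such that $e$ is absolutely continuous on $\partial(t\Pi)$ and the integral of $t^{-1}|e|+|De|$ over this curve is $o(t)$. Hence there are arbitrarily small $t>0$ for which the parallelogram $R=z+t\Pi$ satisfies
\begin{equation}\label{goodpar}
|e|\le(1-\theta)t\ \text{ on }\partial(t\Pi),\qquad\theta\int_Rg^2\le g(z)^2|R| .
\end{equation}
In particular, $F\ne F(z)$ on $\partial R$, so the fiber of $h$ through $z$ misses $\partial R$. The fiber is connected, so it equals $\{z\}$. This proves (i).

The components of $F$ are $1$-Lipschitz functions of $h$. So \eqref{goodpar} shows that the $h$-images of opposite sides of $R$ are at least $2\theta t$ apart. Moreover,
\begin{equation}\label{side}
4t^2=|\det L|\,|R|\ge\theta^2\frac{\sqrt3}2\int_Rg^2 .
\end{equation}

Let $V\subset U$ be open. By Vitali's covering theorem, almost all of $G\cap h^{-1}(V)$ is covered by pairwise disjoint closed parallelograms $R_k\subset h^{-1}(V)$ of the above kind, with parameters $t_k$. Consider finitely many of them. By Youngs' theorem there is a homeomorphism $\tilde h$ so close to $h$ that the quadrilaterals $\tilde h(R_k)$ lie in $V$ and have both widths at least $2\theta^2t_k$. These quadrilaterals are pairwise disjoint. So \eqref{side} and \eqref{B} give
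$$
\theta^6\frac{\sqrt3}2\sum_k\int_{R_k}g^2\le\sum_k4\theta^4t_k^2\le\beta\sum_k\mu(\tilde h(R_k))\le\beta\mu(V).
$$
Taking more and more parallelograms and then letting $\theta\to1$ proves (ii) for open sets. The general case follows from the outer regularity of $\mu$.
\end{proof}

\section{Existence of weakly QC maps}\label{sec:weak}

In this section we prove Theorem \ref{mainweak}. By Example \ref{ex:hex} and Proposition \ref{necessity}, only existence remains. Assume \eqref{B}, and let $K=2\beta/\sqrt3$. If $X$ is a sphere, then any minimizer $h$ is weakly $K$-QC by Proposition \ref{minimizer} and \eqref{analytic}.

Suppose that $X$ is homeomorphic to $\R^2$. Let $U_n\subset X$ correspond to the disk $B(0,n)$ under a fixed homeomorphism. Collapsing $\partial U_n$ to a point gives a sphere $Y_n=\overline U_n/\partial U_n$ with metric
$$
d_n(x,y)=\min\{d(x,y),\ \dist(x,\partial U_n)+\dist(y,\partial U_n)\}.
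$$
Since $d_n\le d$, the quadrilaterals in $U_n$ satisfy \eqref{B} with respect to $d_n$. At most one member of a disjoint family contains the collapsed point, so
$$
N(Y_n,\eps)\le1+\beta\mu(U_n)\eps^{-2}.
$$
Thus there is a minimizer $h_n:\Sp\to Y_n$. Let $\Omega_n=h_n^{-1}(U_n)$. The metrics $d$ and $d_n$ agree locally in $U_n$, so $h_n|\Omega_n$ has the same minimal weak upper gradient for both. Proposition \ref{minimizer} gives
\begin{equation}\label{local}
\int_{h_n^{-1}(A)}g_{h_n}^2\le K\mu(A)\quad\text{for all Borel sets }A\subset U_n .
\end{equation}

Give the sphere $\hat X=X\cup\{\infty\}$ any compatible metric $\hat d$. Choose homeomorphisms $\psi_n:Y_n\to\hat X$ that are the identity on $U_{n-1}$, and put $H_n=\psi_n\circ h_n$. We check that these maps satisfy \eqref{modbound}. Given $\delta>0$, choose $m$ so that $\hat X\setminus U_{m-1}$ has $\hat d$-diameter less than $\delta$. A path of $\hat d$-diameter at least $\delta$ meets $U_{m-1}$. Whether or not it leaves $U_m$, it has a subpath in $U_m$ of $d$-diameter at least some $c=c(\delta)>0$. For $n>m$ we test with $c^{-1}g_{h_n}$ on $h_n^{-1}(U_m)$. By \eqref{local}, the modulus in \eqref{modbound} is at most $K\mu(U_m)/c^2$.

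M\"obius transformations preserve minimizers. So by Lemma \ref{compact} we may assume that $H_n$ converges uniformly, along a subsequence, to a monotone map $H:\Sp\to\hat X$. By monotonicity, both $\Omega=H^{-1}(X)$ and its non-empty complement are connected. Hence $\Omega$ is conformally equivalent to $\R^2$ or $\mathbb D$. The restriction $h=H|\Omega:\Omega\to X$ is monotone.

Let $V\Subset X$ and $W\Subset h^{-1}(V)$ be open. For large $n$ we have $H_n=h_n$ on $W$ and $h_n(W)\subset V$. Also, $h_n\to h$ uniformly on $W$ with respect to $d$. By \eqref{lsc} and \eqref{local}, $h$ is Sobolev in $W$ and $\int_Wg_h^2\le K\mu(V)$. By exhaustion and outer regularity,
$$
\int_{h^{-1}(A)}g_h^2\le K\mu(A)\quad\text{for all Borel sets }A\subset X.
$$
So $h$ is weakly $K$-QC by \eqref{analytic}. This proves Theorem \ref{mainweak}.

\section{Invertibility of $h$}\label{sec:inv}

We now show that \eqref{U} prevents minimizers from collapsing continua. As in \cite[Section 7]{NR2}, we look for a bad quadrilateral near the image of a non-trivial fiber. Here both moduli have to be large, and Proposition \ref{minimizer}(i) lets us achieve this.

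\begin{proposition}\label{injective}
Suppose that $(X,\mu)$ satisfies \eqref{U}. Let $\Omega\subset\Sp$ and $U\subset X$ be open, and let $h:\Omega\to U$ be a monotone Sobolev map satisfying \eqref{weak}. If $g_h=0$ almost everywhere on the union of the non-trivial fibers, then $h$ is a homeomorphism.
\end{proposition}

\begin{proof}
Since $h$ is proper, it suffices to prove injectivity. Suppose that $E=h^{-1}(p)$ is non-trivial. Choose a stereographic coordinate so that $E\subset\R^2$ and the projection of $E$ to the vertical axis is an interval $I$ of length $\ell>0$. Let $\delta>0$. By properness there is a Jordan region $V\subset U$, with $p\in\inte V$, such that the compact set $W=h^{-1}(V)$ lies in $\R^2$ and
$$
|W\setminus E|<\delta .
$$

We first surround $p$ by a curve over which the fibers are small. Let $S$ be the union of the non-trivial fibers in $W$, and let $u=d(p,h(\cdot))$. Then $\nabla u=0$ almost everywhere on $S$. So for almost every horizontal or vertical line $\Lambda$, the function $u$ is locally absolutely continuous on $\Lambda\cap\Omega$, with derivative zero almost everywhere on $\Lambda\cap S$. For these lines $u(\Lambda\cap S)$ has measure zero. Choose a countable dense family of such lines in each of the two directions. Every fiber in $S$ meets one of them, and $u$ is constant on fibers. Hence $u(S)$ has measure zero.

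Choose a small $t>0$ outside $u(S)$. The set $\{x\in V:d(p,x)=t\}$ separates $p$ from $\partial V$ and misses the compact set
$$
T=\{q\in V:\ \diam h^{-1}(q)\ge\ell/4\}.
$$
Approximate $d(p,\cdot)$ by a smooth function and take a separating component of a regular level set, as in Lemma \ref{onecut}. We obtain a Jordan region $Q\subset\inte V$ with $p\in\inte Q$ and $\partial Q\cap T=\emptyset$.

We next choose the edges of $Q$. For $y\in I$, let $\gamma_y$ be the horizontal segment that starts at the rightmost point of $E$ at height $y$ and runs to the right until it first meets $h^{-1}(\partial Q)$. Apart from its initial point, $\gamma_y$ lies in $W\setminus E$. The path $h\circ\gamma_y$ joins $p$ in $Q$ to a point $q(y)\in\partial Q$. The map $q$ is Borel, since both rightmost points and first hitting times of compact sets are semicontinuous. Let $\nu$ be the image of Lebesgue measure on $I$ under $q$. It has total mass $\ell$. Every point has mass less than $\ell/4$, because $\partial Q\cap T=\emptyset$. Cutting $\partial Q$ at a base point and at the three quartiles of $\nu$ therefore gives four non-degenerate closed arcs $\zeta_1,\dots,\zeta_4$ with $\nu(\zeta_k)\ge\ell/4$.

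If $\rho$ is admissible for $\{\gamma_y:q(y)\in\zeta_k\}$, then
$$
\frac\ell4\le\int_{W\setminus E}\rho\le\delta^{1/2}\Big(\int\rho^2\Big)^{1/2}.
$$
So \eqref{weak} gives
$$
\modu(\{p\},\zeta_k;Q)\ge\frac{\ell^2}{16K\delta},\qquad k=1,\dots,4 .
$$
Now let $\rho$ be admissible for $M_i(Q)$. Paths can be concatenated at $p$, so $2\rho$ is admissible either for the paths joining $p$ to $\zeta_i$ in $Q$ or for those joining $p$ to $\zeta_{i+2}$. Therefore
$$
M_i(Q)\ge\frac{\ell^2}{64K\delta},\qquad i=1,2 .
$$
For small $\delta$ this contradicts \eqref{U}.
\end{proof}

\section{Regularity of $h^{-1}$ and quasiconformality of $h$}\label{sec:qc}

In this section we prove the remaining modulus inequality and deduce Theorem \ref{main}. The letter $C$ denotes absolute constants.

\begin{proposition}\label{inverse}
Suppose that $(X,\mu)$ satisfies \eqref{U}. Let $\Omega\subset\Sp$ and $U\subset X$ be open, and let $h:\Omega\to U$ be a homeomorphism satisfying \eqref{weak}. Then
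$$
\modu(h\Gamma)\le C\kappa e^{2\pi K\kappa}\modu(\Gamma)
$$
for every path family $\Gamma$ in $\Omega$.
\end{proposition}

Condition \eqref{U} does not say which of the two moduli is bounded. We get around this by using quadrilaterals with one very short edge.

\begin{lemma}\label{ring}
In the setting of Proposition \ref{inverse}, let $\overline B(z,2r)\subset\Omega$ be a spherical disk, $r<1$. Then
$$
\modu\big(h\overline B(z,r),\,h\partial B(z,2r);\,h\overline B(z,2r)\big)\le M:=20\kappa e^{2\pi K\kappa}.
$$
\end{lemma}

\begin{proof}
In a suitable conformal coordinate, $B(z,r)$ is the unit disk and $B(z,2r)$ is a concentric disk of radius at least $2$. A path joining their boundaries has a subpath that joins the long sides of $R=[1,\frac43]\times[-\frac43,\frac43]$ in $R$, or does the same in one of the three rotations of $R$ by multiples of $\pi/2$. It suffices to consider $R$.

Choose an integer $m$ with $4e^{2\pi K\kappa}<m\le5e^{2\pi K\kappa}$. Divide the left side of $R$ into $m$ equal segments $I_k$. Let $R_k$ be $R$ regarded as a quadrilateral with $\zeta_1=I_k$ and with the right side as $\zeta_3$. Paths joining these two edges cross an annulus with radii $4/(3m)$ and $1/3$. So $M_1(R_k)\le2\pi/\log(m/4)$, and by \eqref{weak},
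$$
M_2(hR_k)\ge\frac{M_2(R_k)}K\ge\frac{\log(m/4)}{2\pi K}>\kappa .
$$
Now \eqref{U} forces $M_1(hR_k)\le\kappa$. Summing over $k$ and over the four rectangles gives the bound $4m\kappa\le M$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{inverse}]
We construct a weak upper gradient of $f=h^{-1}$ by the method of \cite[Section 11]{Ra}; see also \cite[Section 3]{MW}. For small $r>0$, take a maximal $r$-separated set in $\Sp$, and keep the points $z_i$ with $\overline B(z_i,2r)\subset\Omega$. Let $\rho_i$ be admissible for the family in Lemma \ref{ring} with $z=z_i$, such that $\rho_i=0$ outside $h\overline B(z_i,2r)$ and $\int\rho_i^2\,d\mu\le2M$. Put
$$
\sigma_r=2r\sum_i\rho_i .
$$
The disks $\overline B(z_i,2r)$ have bounded overlap and area comparable to $r^2$. Thus, for compact $F\subset\Sp$,
$$
\int_{f^{-1}(F)}\sigma_r^2\,d\mu\le CM\,|\{z:\dist(z,F)\le4r\}| .
$$
In particular, $\sigma_r$ converges weakly in $L^2(\mu)$ to a Borel function $\sigma\ge0$ along some sequence $r\to0$. By weak lower semicontinuity,
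\begin{equation}\label{sigma}
\int_{f^{-1}(F)}\sigma^2\,d\mu\le CM|F|
\end{equation}
for compact $F$. By inner regularity the same holds for Borel sets.

Let $\gamma$ be a non-constant rectifiable path in $U$. For small $r$ the disks $\overline B(z_i,r)$ cover the continuum $f(|\gamma|)$, so at least $\diam f(|\gamma|)/(2r)$ of them meet it. Moreover, $f(|\gamma|)$ is not contained in any $\overline B(z_i,2r)$. Hence
$$
\int_\gamma\sigma_r\,ds\ge\diam f(|\gamma|)\quad\text{for all small }r .
$$
By Mazur's lemma, convex combinations of the tails of our sequence converge to $\sigma$ strongly. By Fuglede's lemma, along a subsequence their integrals over $\gamma$ converge to $\int_\gamma\sigma\,ds$, for all $\gamma$ outside a family of modulus zero. Thus $\sigma$ is a weak upper gradient of $f$. The claim follows from \eqref{sigma} and \eqref{analytic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
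Suppose that a $K$-QC homeomorphism exists. Then \eqref{B} holds with $\beta=K$ by Proposition \ref{necessity}. Also, \eqref{U} holds with $\kappa=K$, since $\min\{M_1,M_2\}\le1$ in a model surface.

Conversely, assume \eqref{B} and \eqref{U}. Put $K=2\beta/\sqrt3$ and
$$
K'=\max\{K,\,C\kappa e^{2\pi K\kappa}\},
$$
with $C$ as in Proposition \ref{inverse}. We show that the map $h$ of Section \ref{sec:weak} is $K'$-QC. If $X$ is a sphere, this follows from Propositions \ref{minimizer}, \ref{injective} and \ref{inverse}.

If $X$ is a plane, then the same propositions, with \eqref{local} and \eqref{analytic}, show that each $h_n:\Omega_n\to U_n$ is a $K'$-QC homeomorphism. Let $W\Subset\Omega$ be a domain on which $h$ is not constant, and choose $m$ with $h(\overline W)\subset U_m$. For large $n$, the maps $h_m^{-1}\circ h_n:W\to\Sp$ are $(K')^2$-QC embeddings. They converge uniformly to $h_m^{-1}\circ h$. A non-constant uniform limit of such embeddings is injective \cite[Section 21]{Va}. Since the domains $W$ exhaust $\Omega$, the map $h$ is injective, and so it is a homeomorphism. By Proposition \ref{inverse} it is $K'$-QC.
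\end{proof}

Corollary \ref{cor} follows from Theorem \ref{main} and Example \ref{ex:haus}.

\section{Concluding remarks}\label{sec:rem}

For $\mu=\haus^2$, Theorem \ref{mainweak} and Example \ref{ex:haus} give $K=8/(\sqrt3\pi)$, whereas the sharp value for this particular measure is $4/\pi$ \cite{NR2}. Our maps also attain that value. Indeed, at almost every $z\in G$ the approximate metric differential of a minimizer is the norm $v\mapsto\sup_i|\nabla u_i(z)\cdot v|$. By \eqref{isotropy}, the ellipse of maximal area in its unit ball is the disk of radius $1/g(z)$. The unit ball then has area at most $4/g(z)^2$ by the volume ratio bound \cite{Ba}, so the Jacobian is at least $\pi g(z)^2/4$. Since $h$ is injective on $G$, the area formula \cite{Ka} gives Proposition \ref{minimizer}(ii) with constant $4/\pi$. Section \ref{sec:weak} then applies unchanged.

We have only treated planes and spheres. Ikonen \cite{Ik} proved that a surface with locally finite $\haus^2$ that is covered by QC images of planar domains is QC equivalent to a Riemannian surface. So for this measure, \eqref{U} is sufficient for QC uniformization on every surface without boundary.

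For metric planes with $\mu=\haus^2$, Corollary \ref{cor} and Romney's theorem \cite{Ro} show that \eqref{U}, with any $\kappa$, yields a $\pi/2$-QC parametrization. Hence it implies $M_1M_2\le\pi^2/4$. For general measures there is no universal bound, as one sees by multiplying $\mu$ by a constant. If \eqref{U} is strengthened to $M_1M_2\le\kappa^2$, then the subdivision in Lemma \ref{ring} is not needed, and Proposition \ref{inverse} holds with the constant $CK\kappa^2$. Under \eqref{U} alone our bound is exponential.

\begin{question}
Can the dilatation in Theorem \ref{main} be bounded by a polynomial in $\beta$ and $\kappa$?
\end{question}

\end{document}
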